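\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\QED}{\hfill Q. E. D.\medskip}

\begin{document}

\title[Stable singularities of the symplectic mean curvature flow]
{A stable singularity of the symplectic mean curvature flow and its exact blow-up rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact K\"ahler-Einstein surface and $\Sigma$ an embedded symplectic surface in $M$. We prove that the symplectic isotopy class of $\Sigma$ contains an open set of surfaces whose mean curvature flows all end in the same kind of singularity. It occurs at one point and at a finite time $T$, the blow-up limit is a Joyce-Lee-Tsui translating soliton, the tangent flow is a pair of planes meeting along a line, and
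$$\max|H|=(1+o(1))\sqrt{\frac{\log\log(1/(T-t))}{T-t}}.$$
No symmetry and no Lagrangian condition is imposed. In ${\bf CP}^2$ the initial surfaces can be spheres of degree two with arbitrarily small K\"ahler angle.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g,\omega)$ be a K\"ahler surface and $\Sigma$ a closed oriented surface immersed in $M$. The K\"ahler angle $\alpha$ of $\Sigma$ is given by $\omega|_\Sigma=\cos\alpha\,d\mu_\Sigma$, and $\Sigma$ is symplectic when $\cos\alpha$ is positive. If $M$ is Einstein, the mean curvature flow keeps $\Sigma$ symplectic and has no type I singularity (Chen-Li \cite{CL1}, Wang \cite{W1}). One would like to use this flow to turn symplectic surfaces into holomorphic curves. Han-Li \cite{HL2} did so in ${\bf CP}^2$ under the hypotheses $\cos\alpha\geq\sqrt{30}/6$ and $|A|^2\leq\frac23|H|^2+\frac12k$, where $k$ is the holomorphic sectional curvature. They conjectured that no such hypotheses are needed when the scalar curvature is positive.

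To go beyond pinching, one has to know which type II singularities occur and which of them survive a perturbation of the initial surface. Tangent flows are unions of planes \cite{CL2}, so the information lies at smaller scales. Han-Li \cite[Conjectures 1 and 2]{HL1} conjectured that type II blow-up limits are always minimal, and never translating solitons. Joyce-Lee-Tsui \cite{JLT} constructed Lagrangian translators which are symplectic for a second K\"ahler form, with arbitrarily small K\"ahler angle, and asked whether they occur as blow-up limits; see also \cite{NT}, \cite{HLS}. Joyce \cite[Conjecture 3.33]{J} predicted that such singularities form when a holomorphic ``teardrop'' shrinks. Lotay-Schulze-Sz\'ekelyhidi \cite{LSS} characterized translators among ancient Lagrangian flows by their blow-downs, and these translators are classified in \cite{X}. Sz\'ekelyhidi \cite{Sz} constructed neck pinches that are stable among Lagrangian flows, and left the existence of teardrop singularities open. Stolarski-Su \cite{SS} constructed Lagrangian singularities with precise dynamics. In the examples of \cite{Sz} and \cite{SS} the singularity model is minimal.

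In this paper we give a complete description of a singularity that is stable under all perturbations. Let $\Sigma_t$, $0\leq t<T<\infty$, be a mean curvature flow of closed surfaces in a four-manifold, and put $V(t)=\max_{\Sigma_t}|H|$. We say that it has a {\it translating singularity} if there are points $X(t)\in\Sigma_t$ tending to a point $Y_\infty$ such that, in normal coordinates at $Y_\infty$ and as $t\to T$:
\begin{itemize}
\item[(i)] the curvature stays bounded outside every neighborhood of $Y_\infty$;
\item[(ii)] $V(t)(\Sigma_t-X(t))$ converges smoothly to a Joyce-Lee-Tsui translator of unit speed;
\item[(iii)] $(T-t)^{-1/2}\Sigma_t$ converges to two planes which meet along a line;
\item[(iv)] $\dist(X(t),Y_\infty)=(2+o(1))(T-t)V(t)$, and
$$V(t)=(1+o(1))\sqrt{\frac{\log\log(1/(T-t))}{T-t}}.$$
\end{itemize}
The limits are taken over all $t\to T$, without passing to a subsequence.

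\begin{theorem}\label{main}
In each of the following cases there is a closed surface $\Sigma_0$ such that the mean curvature flow of every surface in a $C^\infty$ neighborhood of $\Sigma_0$ has a translating singularity.
\begin{itemize}
\item[(1)] $M$ is any compact K\"ahler-Einstein surface, and $\Sigma_0$ is embedded and symplectically isotopic to any given embedded symplectic surface.
\item[(2)] $M={\bf CP}^2$, and $\Sigma_0$ is an embedded sphere of degree two with $\cos\alpha$ as close to $1$ as we please.
\item[(3)] $M$ is a flat four-torus, and $\Sigma_0$ is an immersed Lagrangian surface whose Lagrangian angle is as small as we please.
\end{itemize}
\end{theorem}

Thus the conjectures of \cite{HL1} and \cite{HL2} cannot be rescued by perturbing the initial surface, and the singularity predicted by Joyce is stable. The rate in (iv) depends neither on $M$ nor on the initial surface. It is the rate that Angenent-Vel\'azquez \cite{AV} found for cusps of plane curves.

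A Joyce-Lee-Tsui translator joins two nearly intersecting sheets at a tip, whose speed is inversely proportional to the gap between the sheets. We let such a tip run into a transverse double point. The difficulty is that the tip acts back on the sheets at each of infinitely many scales, and these effects are not obviously summable. The main point is a function of the Gauss map whose Gaussian integral decreases, because of a flux identity on the translator (Lemma \ref{flux}). It keeps the sheets from drifting, and it also determines the rate.

We treat only translators of small angle. We expect the theorem to hold for every angle.

\section{Preliminaries}

We use coordinates $(s,x,w,v)$ on ${\bf R}^4$, with the Euclidean metric $g_0$, and put
$$z_1=s+iw,\qquad z_2=x+iv,\qquad \zeta=s+ix,$$
$$\omega_0=ds\wedge dw+dx\wedge dv,\qquad \Omega=dz_1\wedge dz_2,$$
$$\omega_0'=dx\wedge dv-ds\wedge dw,\qquad \Omega'=d\bar z_1\wedge dz_2.$$
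The word Lagrangian refers to $\omega_0$. The K\"ahler form of $M$ will be modelled on ${\rm Re}\,\Omega$. Graphs over the $\zeta$-plane are written $f=(w,v)$. For an oriented plane $\nu$, the unit vectors
$$J=({\rm Re}\,\Omega,{\rm Im}\,\Omega,\omega_0)(\nu),\qquad J'=({\rm Re}\,\Omega',{\rm Im}\,\Omega',\omega_0')(\nu)$$
identify the Grassmannian with $S^2\times S^2$. Let $q(\nu)$ be the squared distance from $\nu$ to the $\zeta$-plane. We write $c,C$ for positive constants, and $a\asymp b$ for $ca\leq b\leq Ca$.

Let $g$ be a metric on the unit ball with $\|g-g_0\|_{C^{10}}\leq\varepsilon_g$, where $\varepsilon_g$ is small. Let $\nu$ also denote the Gauss map, in these coordinates, of a mean curvature flow for $g$. When $g=g_0$ it solves the harmonic map heat flow \cite{W2}. In general the same computation gives, for every smooth function $F$ on the Grassmannian,
\begin{equation}\label{gauss}
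\heat F(\nu)=-\Hess F(\nabla\nu,\nabla\nu)+O(\varepsilon_g(1+|A|^2)),
\end{equation}
and $|\nabla\nu|^2=|A|^2$ up to the same error. We also recall from \cite{CL1}, \cite{W1} that
\begin{equation}\label{Aev}
\heat|A|^2\leq-2|\nabla A|^2+C|A|^4+C.
\end{equation}
The next lemma is a device of Ecker-Huisken \cite{EH}.

\begin{lemma}\label{sub}
There are $K_0,q_0>0$ such that, where $q\leq q_0$, the functions $q$ and $Q=|A|^2e^{K_0q}$ satisfy
$$\heat q\leq C\varepsilon_g,\qquad \heat Q\leq-cQ^2+C.$$
\end{lemma}

\pf For small $q$ we have $\heat q\leq-|A|^2+C\varepsilon_g$ and $|\nabla q|^2\leq Cq(1+|A|^2)$. By (\ref{Aev}) and Cauchy-Schwarz,
$$e^{-K_0q}\heat Q\leq(C-K_0+CK_0^2q)|A|^4+C(K_0)(1+|A|^2).$$
Take $K_0$ large and then $q_0$ small. \QED

We take $q_0$ so small that planes with $q\leq q_0$ are graphs of slope at most $1/100$. The usual cutoff argument gives the {\it interior estimate}: if $q\leq q_0$ in $B_r(X)\times[t-r^2,t]$ with $r\leq1$, then $|A|(X,t)\leq C/r$.

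Let $r$ be the distance to a point $X_*$, let $\tau=T_*-t$, and put $\Phi=(4\pi\tau)^{-1}e^{-r^2/4\tau}$. For a compactly supported function $k$, Huisken's formula \cite{Hu} reads
\begin{equation}\label{huisken}
\frac d{dt}\int k\Phi=\int\Big(\heat k-k\Big|H+\frac{r\nabla^\perp r}{2\tau}\Big|^2+O\Big(\frac{|k|r^2}\tau\Big)\Big)\Phi .
\end{equation}
The error term is absent when $g$ is flat.

We now recall the translators of \cite{JLT}. For $\mu>0$ put
$$P(y)=\frac{e^{y^2}-1}{y^2}+\frac{e^{y^2}}\mu,\qquad\theta(y)=\int_0^yP^{-1/2},$$
$$\gamma(y)=\sqrt{\mu+y^2}\,\exp\Big(\frac{i\pi}2-i\int_0^y\frac{dt}{(\mu+t^2)\sqrt{P(t)}}\Big).$$
The surface $\LL_\mu$ is parametrized by
$$z_1=\tfrac12(y^2-\xi^2)-i\theta(y),\qquad z_2=\xi\gamma(y),\qquad(y,\xi)\in{\bf R}^2.$$
A Joyce-Lee-Tsui translator is any surface similar to some $\LL_\mu$.

We have $\bar\gamma\gamma'=y-i\theta'$. Write the argument of this number as $-\beta$, with $0<\beta<\pi$. Then $\sin\beta=\sqrt\mu\,e^{-y^2/2}/|\gamma|$, and differentiating this identity gives $\arg\gamma'=\arg\gamma-\beta=\theta$. With $n^2=|\gamma|^2+\xi^2$, the induced metric is $n^2(|\gamma'|^2dy^2+d\xi^2)$, and
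\begin{equation}\label{JJ}
\begin{split}
&J=(\cos\theta,\sin\theta,0),\\
&J'_1+iJ'_2=e^{i\theta}\,\frac{\xi^2+|\gamma|^2e^{2i\beta}}{n^2},\qquad J_3'=\frac{2\sqrt\mu\,\xi e^{-y^2/2}}{n^2}.
\end{split}
\end{equation}
We fix a small $\mu$ and write $\LL=\LL_\mu$. The number $\varphi=\theta(\infty)$ is increasing in $\mu$ and at most $\sqrt{\pi\mu/2}$. The following facts are read off from the formulas.
\begin{itemize}
\item[(L1)] $\LL$ is Lagrangian with angle $\theta=-w$. Hence $H=e_s^\perp$, and $\LL+te_s$ is a mean curvature flow. We have $|H|\leq1$, with equality at the {\it tip} $y=\xi=0$.
\item[(L2)] The tip is the only point where $J'=(-1,0,0)$, and $J'$ is a local diffeomorphism there.
\item[(L3)] The projection to the $\zeta$-plane is even in $(y,\xi)$, and is two-to-one with positive Jacobian away from the tip. Over $|\zeta|\geq1$, $\LL$ is the graph of a two-valued gradient $\pm\nabla G$, and $q\leq C\mu$. On the sheet $y>0$ we have $w<0$ and $xv\geq x^2\tan\varphi$.
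\item[(L4)] Put $d=s+|x|$. Where $d\geq2$, the sheets $\pm y>0$ differ from the planes
$$P^\pm=\{w=\mp\varphi,\ v=\pm x\tan\varphi\}$$
by $O(e^{-d/4})$, together with all derivatives.
\end{itemize}
For (L3) and (L4), note that $|\zeta|\leq\frac12(y^2+\xi^2)$, so that $y^2\geq d$.

Let $\nu_0^\pm$ be the directions of $P^\pm$. Near these two planes put $b=\frac12(\arg\Omega-\arg\Omega')$. On the graph of a linear map $(w,v)$, $b$ equals $\partial_sw$ up to terms quadratic in the distance to $\nu_0^\pm$. If $\nu^\pm$ are the graphs of linear maps $f^\pm$ and are close to $\nu_0^\pm$, put
$$\kappa=\frac{\det(Df^+-Df^-)}{4\tan\varphi},\qquad m^2=\dist^2(\nu^+,\nu_0^+)+\dist^2(\nu^-,\nu_0^-).$$
The number $\kappa$ measures how transverse the two planes are, and $b(\nu^+)-b(\nu^-)=2\kappa+O(m^2)$. Fix a smooth function $F_*\geq1$ on the Grassmannian such that
$$F_*=F_0\pm b+C_*\dist^2(\cdot,\nu_0^\pm)\quad\text{near }\nu_0^\pm,$$
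with constants $F_0$ and $C_*$. For $C_*$ large we have $\Hess F_*\geq1$ near $\nu_0^\pm$, and
\begin{equation}\label{Fsum}
2\kappa+m^2\leq F_*(\nu^+)+F_*(\nu^-)-2F_0\leq2\kappa+Cm^2 .
\end{equation}
The function $F_*$ cannot be convex everywhere. The following identity takes the place of convexity.

\begin{lemma}\label{flux}
We have
$$\int_\LL\Hess F_*(\nabla\nu,\nabla\nu)\,e^s=2\sqrt{2\pi\mu}>0,$$
and the integral converges absolutely.
\end{lemma}

\pf By (\ref{JJ}), $|\nabla\nu|^2e^s\,d\mu_\LL\leq C(1+|y|)^Ce^{-(y^2+\xi^2)/2}dy\,d\xi$. On the translator, (\ref{gauss}) says that the integrand is ${\rm div}(e^s\nabla F_*(\nu))$. So the integral over $|y|\leq R$ is the flux through the curves $y=\pm R$. For large $y$,
$$b=-\tfrac12\arg(\xi^2+|\gamma|^2e^{2i\beta}),\qquad\beta=(1+o(1))\sqrt\mu\,e^{-y^2/2}/y .$$
Hence $e^{y^2/2}\partial_yb$ is bounded and tends to $\sqrt\mu$ for each $\xi$. Also $|\gamma'|\to1$, and the quadratic term in $F_*$ contributes nothing in the limit. The flux through $y=R$ therefore tends to $\sqrt\mu\int e^{-\xi^2/2}d\xi$. The symmetry $(w,v)\mapsto-(w,v)$ exchanges the two sheets and changes the sign of $b$, so the flux through $y=-R$ has the same limit. \QED

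\section{A rigidity theorem}

In this section we show that an ancient flow which always looks like $\LL$ is a Joyce-Lee-Tsui translator. The flow is not assumed to be Lagrangian.

Let $N$ be an immersed disc or plane. We say that $N$ has an {\it $\varepsilon$-tip} at $X\in N$ if $J'=(-1,0,0)$ at $X$ and the following hold with $\rho=|A_\LL|(0)/|A|(X)$.
\begin{itemize}
\item[(T1)] The part of $\rho^{-1}(N-X)$ over $|\zeta|\leq1/\varepsilon$ is a normal graph over part of $\LL$, with $C^4$ norm at most $\varepsilon$.
\item[(T2)] Outside the {\it tip disc} $|\zeta-\zeta(X)|<\rho$, $N$ is a two-valued graph with $q\leq q_0$.
\end{itemize}
We put $\sigma=s(X)$ and $d=s-\sigma+|x-x(X)|$. Over $d\geq2\rho$ the surface consists of two graphs $f^\pm$, labelled as for $\LL$. We write $\hat f=f^+-f^-=(\hat w,\hat v)$.

By (L2), for small $\varepsilon$ the point $X$ is unique and moves smoothly along a flow. The quantities $\rho X'$ and $\rho\rho'$ depend continuously on the $4$-jet of the rescaled surface at $X$. Comparing with the flow $\LL+te_s$, we get
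\begin{equation}\label{speed}
X'=(e_s+O(\varepsilon))/\rho,\qquad|\rho'|\leq C\varepsilon/\rho .
\end{equation}

\begin{theorem}\label{rigid}
For every $C_0$ there is $\varepsilon>0$ with the following property. Let $N_t$, $t\leq0$, be a mean curvature flow of properly immersed planes in ${\bf R}^4$, for a constant metric within $\varepsilon$ of $g_0$. Suppose that each $N_t$ has an $\varepsilon$-tip with $1/100\leq\rho\leq100$, that $|A|\leq C_0$, and that $|A|\leq C_0e^{-d/C_0}$ where $d\geq2\rho$. Then $N_t$ is a Joyce-Lee-Tsui translator.
\end{theorem}

\pf Translate and scale so that $X(0)=0$ and $\rho(0)=1$. By (\ref{speed}), $\sigma(t)\leq-c|t|$. Below, ``small'' means tending to zero with $\varepsilon$.

{\it Step 1: the asymptotic planes.} Both $D^2f^\pm$ and $\partial_tf^\pm$ are $O(e^{-cd})$. Hence there are affine maps $a^\pm$, independent of $t$, such that $f^\pm-a^\pm$ and its first derivatives are $O(e^{-cd})$. By this uniform decay and (T1), the graphs of $a^\pm$ are close to $P^\pm$.

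The map $a^+-a^-$ is bounded along the unbounded path $\zeta(X(t))$, again by (T1). So its linear part has rank one. Its image is then a line close to $\{w=-2\varphi\}$, and it has no zero. Thus the two asymptotic planes are disjoint and have a common direction. After an affine change of coordinates close to the identity and a corresponding scaling of the metric, the metric is $g_0$ and the planes are the asymptotic planes of some $\LL'=\LL_{\mu'}$, with $\mu'$ close to $\mu$.

{\it Step 2: $N_t$ is a Lagrangian translator.} We follow \cite{LSS} in comparing two solutions of the heat equation. Let $k\geq0$ be a subsolution of polynomial growth with $k\leq Ce^{-cd}$ where $d\geq2\rho$. Then $k=0$. Indeed, the flow has quadratic area growth, so by (\ref{huisken}) the value of $k$ at a fixed point is at most its Gaussian integral at any earlier time $t$. On the ball of radius $c|t|$ about that point we have $d\geq c|t|$, so this integral tends to zero as $t\to-\infty$.

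The vector $J$ stays close to $(1,0,0)$, and $\heat J=|\nabla J|^2J$. A direct computation gives
$$\heat\frac{J_3^2}{J_1^3}\leq\frac{J_3^2}{J_1^3}\big(6|\nabla\log J_1|^2-|\nabla J|^2\big)\leq0 .$$
Hence $J_3=0$, and $N_t$ is Lagrangian. Its Lagrangian angle $\theta$ and the coordinate $w$ both solve the heat equation. Taking $k=(\theta+w)^2$ gives $\theta=-w$, and so $N_t=N_0+te_s$.

{\it Step 3: comparison with $\LL'$.} Choose a field of Lagrangian planes along $\LL'$ which is transverse to $\LL'$ and is the $(w,v)$-plane over $|\zeta|\geq R$, for a fixed large $R$. Then $N_0=\{Z+\eta(Z):Z\in\LL'\}$, where $\eta$ is a section of this field that is small on compact sets. The form $\omega_0(\eta,dZ)+\frac12\omega_0(\eta,d\eta)$ is closed, so it equals $dU$ for a function $U$ on $\LL'$. This is Weinstein's chart: $\eta$ is a smooth function of $(Z,dU)$, and over $|\zeta|\geq R$ the function $U$ is, up to sign, the difference of the two potentials.

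Both surfaces satisfy $\theta+w=0$. Hence $U$ solves a linear elliptic equation with no term of order zero. Over $|\zeta|\geq R$ the potentials solve ${\rm tr}\arctan D^2G+G_s=0$, so there the equation is
$$a^{ij}U_{ij}+U_s=0,\qquad0<(a^{ij})\leq I .$$
The function $U$ grows at most quadratically. In the sector $|x|\leq2s$ it tends to constants $U^\pm$ on the two sheets, and $U^+-U^-$ is small, by the uniform decay. Translating $\LL'$ by $te_s$ changes $U^+-U^-$ by a fixed nonzero multiple of $t$. After a small translation we may therefore assume that $U^+=U^-=0$.

The function $e^{-s/4}\cosh(x/4)$ is a supersolution, and it grows exponentially outside the sector. Comparing $\pm U$ with arbitrarily small multiples of it, we find $|U|\leq\max_{|\zeta|\leq R}|U|$ everywhere. By the strong maximum principle $U$ is constant, and $N_0=\LL'$. \QED

\section{Curvature estimates}

In this section we define the initial surfaces and estimate the curvature ahead of the tip.

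Let $\lambda>0$ be small, $\zeta_0=-\lambda$ and $\rho_0=(\lambda^2+\lambda^4)/\varphi$. We start from $\rho_0\LL$, translated so that its tip is at $\zeta_0$. Slit the $\zeta$-plane along $\{s<-\lambda,\ x=0\}$, and let $G$ be the potential of the sheet $y>0$ outside the tip disc. Replace the potentials $\pm G$ by $\pm(G+\chi_0E)$, where
$$E=2sx^2-\tfrac13s^3+\lambda^2s+\tfrac23\lambda^3 .$$
The cutoff $\chi_0$ is even in $x$, vanishes on the tip disc and in a thin sector about the slit, equals $1$ where $d\geq2\rho_0$, and satisfies $|D^j\chi_0|\leq C|\zeta-\zeta_0|^{-j}$. Since $E$ and $\nabla E$ vanish at $\zeta_0$, we have $|D^2(\chi_0E)|\leq C(\lambda+|\zeta-\zeta_0|)$. Fix $r_0$ so small that this is much less than $\varphi$ for $|\zeta|\leq6r_0$. Where $d\geq2\rho_0$ the new sheets are
\begin{equation}\label{f0}
f^\pm=\pm f_0+O(\rho_0e^{-d/4\rho_0}),\qquad f_0=(2x^2-s^2-\lambda^4,\ x\tan\varphi+4sx).
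\end{equation}

The surface has the following {\it sign property}: on the sheet $y>0$, $v$ has the sign of $x$ and extends to each side of the slit without vanishing, and $w<0$ on $\{x=0,\ s>-\lambda\}$. For $v$ this follows from (L3) and the evenness in $x$. For $w$, note that $s^2=(1+o(1))\varphi\rho_0$ when $s+\lambda\leq\lambda^{3/2}$, while for larger $s$ the error in (\ref{f0}) is much less than $\lambda^4$. In particular $f\neq0$ away from the tip, and the surface is embedded.

Next we make the boundary independent of $\lambda$. As $\lambda\to0$, the potentials converge in $C^1$ over $r_0\leq|\zeta|\leq6r_0$, and smoothly off the slit. Near the slit the two sheets are distinguished by the sign of $v$, and their limits are $\pm\frac12x|x|\tan\varphi$. Add to them a small fixed multiple of $\pm x\chi_1$, where $\chi_1\geq0$ is even in $x$, is supported in the thin sector and in $|\zeta|>r_0$, and equals $1$ near the slit for $|\zeta|\geq2r_0$. The limit then has nonvanishing gradient for $|\zeta|\geq2r_0$. Over $2r_0\leq|\zeta|\leq3r_0$ we interpolate to a fixed mollification of this limit. The sign property is kept, and the slopes remain $O(\sqrt\mu)$.

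Let $\Delta_\lambda$ be the resulting Lagrangian disc over $|\zeta|\leq5r_0$. It is independent of $\lambda$ over $|\zeta|\geq3r_0$. It satisfies $|A|\leq C/\rho_0$, and $|A|\leq C+C\rho_0^{-1}e^{-d/4\rho_0}$ where $d\geq2\rho_0$.

Let $C_1$ be a constant. Let $M$ be a closed Riemannian four-manifold whose curvature, its first three derivatives and the inverse injectivity radius are less than $C_1$. Suppose that $M$ contains a unit coordinate ball on which $\|g-g_0\|_{C^{10}}<\lambda^{100}$. We call a closed immersed surface $\Sigma_0\subset M$ {\it admissible} if:
\begin{itemize}
\item it contains a disc which is a normal graph over $\Delta_\lambda$ with $C^{10}$ norm less than $\lambda^{100}$;
\item the rest of $\Sigma_0$ has $|A|<C_1$, and has distance more than $1/C_1$ from the part of $\Delta_\lambda$ over $|\zeta|\leq4r_0$.
\end{itemize}
This is an open condition.

We use two results of Chen-Yin \cite{CY}. The first is that complete flows with bounded second fundamental form are determined by their initial data. The second is pseudolocality: if the initial surface is a single graph with $|A|\leq1/r$ in a ball of small radius $r$, then $|A|\leq C/r$ in the concentric ball of radius $r/C$ for $t\leq r^2/C^2$.

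Let $\Gamma\subset\Sigma_0$ be the curve over $|\zeta|=4r_0$. By pseudolocality, the curvature of the flow is bounded near $\Gamma$ up to a time $t_0>0$ independent of $\lambda$. By (\ref{Aev}) and the maximum principle, it is then bounded outside $\Gamma$ as well, after decreasing $t_0$. It remains to study the disc inside $\Gamma$, which we denote by $N_t$. All times below will be $O(\lambda^3)$. We extend $X(t)$ and $\rho(t)$ to $t<0$ by uniform motion with velocity $e_s/\rho(0)$.

\begin{lemma}\label{tail}
Suppose that $N_t$ has an $\varepsilon$-tip for $0\leq t\leq t_1\leq t_0$, and that $\rho(t)\leq10\rho(t')$ whenever $t'\leq t$. Then $q\leq q_0/2$ outside the tip disc, $|A|\leq C/\rho$ everywhere, and where $d\geq2\rho$,
\begin{equation}\label{tail1}
|A|^2\leq C+C\int_{-\infty}^t\rho(t')^{-4}\exp\Big(-c\,\frac{d+\sigma(t)-\sigma(t')}{\rho(t')}\Big)dt' .
\end{equation}
If moreover $\rho(t')\leq10\rho(t)+\delta_1(\sigma(t)-\sigma(t'))$ for all $t'\leq t$, with $\delta_1$ small, then the integral is at most
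\begin{equation}\label{tail2}
C\rho(t)^{-2}\big(e^{-cd/\rho(t)}+e^{-c/\delta_1}\big).
\end{equation}
The constants do not depend on $\varepsilon$ or $\lambda$.
\end{lemma}

\pf The first two claims follow from Lemma \ref{sub} and the maximum principle outside the tip disc. The boundary values are controlled by (T1) and by pseudolocality.

Let $\ell$ be one of $s+x$, $s-x$ and $s$, and write $\ell(t)=\ell(X(t))$. With $c_1=1/120$ put
$$B=\int_{-\infty}^t\rho(t')^{-4}\exp\Big(-c_1\frac{\ell-\ell(t')}{\rho(t')}+3c_1^2\frac{t-t'}{\rho(t')^2}\Big)dt' .$$
Since $|\nabla\ell|^2\leq2+O(\varepsilon_g)$ and $\heat\ell=O(\varepsilon_g)$, each exponential is a supersolution, and hence so is $B$. Consider the region $\ell-\ell(t)\geq2\rho(t)$. On its moving boundary $B\geq c\rho^{-2}$, by the contribution of $t-\rho^2\leq t'\leq t$. At $t=0$ the function $1+B$ dominates a multiple of $Q$. Hence $Q\leq C(1+B)$ in this region.

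By (\ref{speed}), $\ell(t)-\ell(t')\geq(t-t')/(20\rho(t'))$. So the positive term in the exponent is at most half the size of the negative one. Choosing the sign in $\ell=s\pm x$ so that $\ell-\ell(t)=d$, we get (\ref{tail1}).

For (\ref{tail2}) use the variable $l=\sigma(t)-\sigma(t')$, for which $dt'\asymp\rho(t')\,dl$. If $l\leq\rho(t)/\delta_1$, then $\rho(t')\asymp\rho(t)$, and this range gives the first term. Otherwise $\rho(t')\leq11\delta_1l$, and the integrand with respect to $l$ is at most $C(\delta_1l)^{-3}e^{-c/\delta_1}$. This range gives the second term. \QED

\begin{lemma}\label{blow}
Take a sequence of flows as in Lemma \ref{tail} with $\lambda\to0$, or one such flow, and times $t_i$ with $\rho_i=\rho(t_i)\to0$. Suppose that for each $R$ we have, for large $i$ and all $t\geq0$ in $[t_i-R\rho_i^2,t_i]$,
$$\rho\leq100\rho_i,\qquad\rho|A|\leq Ce^{-cd/\rho}+o(1)\quad\text{where }d\geq2\rho .$$
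If $\varepsilon$ is small in terms of $c$ and $C$, then a subsequence of $\rho_i^{-1}(N_{t_i}-X(t_i))$ converges in $C^5_{loc}$ to a Joyce-Lee-Tsui translator. The limit is determined by the limiting metric and by the directions of its asymptotic planes. If these are $g_0$ and $\nu_0^\pm$, it is $\LL$.
\end{lemma}

\pf The rescaled flows have bounded curvature, so a subsequence converges. If $t_i/\rho_i^2$ is unbounded, we may assume that the limit is ancient, and Theorem \ref{rigid} applies. Otherwise $\lambda\to0$ and the limit starts from a copy of $\LL$, so it is a translating copy of $\LL$ by uniqueness.

A Joyce-Lee-Tsui translator close to $\LL$ is determined by its asymptotic directions up to translation and scaling. These are fixed by the definitions of $X$ and $\rho$. \QED

The constants $c,C$ with which we apply Lemma \ref{blow} will not depend on $\varepsilon$. We now fix $\varepsilon$ accordingly.

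\section{Formation of the singularity}

In this section and the next we prove the following theorem.

\begin{theorem}\label{local}
If $\lambda$ is small enough, depending on $\mu$ and $C_1$, then the mean curvature flow of every admissible surface has a translating singularity.
\end{theorem}

We first follow the flow until a double point has appeared just ahead of the tip. Let $\bar f=(\bar w,\bar v)$ solve the Euclidean graphical mean curvature flow with initial value $f_0$ on $|\zeta|\leq r_0$. We extend this initial value to ${\bf R}^2$ with uniformly bounded derivatives, keeping $\bar w$ even and $\bar v$ odd in $x$. The function $h(s,t)=-\bar w(s,0,t)$ satisfies
\begin{equation}\label{hexp}
\begin{split}
&h=s^2+\lambda^4-b_0t+O(t|s|+t^2),\\
&h_s=2s+O(t),\qquad h_t=-b_0+O(|s|+t),
\end{split}
\end{equation}
where $b_0=4\cos^2\varphi-2>0$.

Suppose that $Y$ is a zero of $\hat f$. We write $\nu^\pm$ for the tangent planes of the two sheets over $Y$. We define $\kappa$ and $m$ from these planes as in Section 2, and put $L=s(Y)-\sigma$.

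\begin{lemma}\label{first}
The flow exists on an interval $[0,t_2]$ with $t_2\asymp\lambda^3$, and satisfies there the hypotheses of Lemma \ref{tail} with $\delta_1=C\lambda$. As $\lambda\to0$, the surfaces $\rho^{-1}(N_t-X)$ converge to $\LL$, uniformly in $t$. At time $t_2$ there is a zero $Y$ of $\hat f$ with
$$L\asymp\lambda^{11/2},\quad\kappa\asymp\lambda^{3/2},\quad m\leq C\lambda,\quad\varphi\rho=(1+o(1))\kappa L,$$
and $|x(Y)-x(X)|=o(L)$. Moreover $|A|\leq C$ over $|\zeta-Y|\leq L/2$.
\end{lemma}

\pf Consider an interval $[0,t_1]$ on which $N_t$ has an $\varepsilon$-tip and
\begin{equation}\label{boot1}
h(\sigma,t)\geq\lambda^7,\qquad\tfrac12\leq\varphi\rho/h(\sigma,t)\leq2 .
\end{equation}
By (\ref{speed}), $\sigma'\asymp1/h(\sigma,t)$. So the tip needs time at least $c\lambda^3$ to reach $s=-\lambda/2$, and it would reach $s=0$ within time $C\lambda^3$. For $t\asymp\lambda^3$ the function $h(\cdot,t)$ has a simple zero at $s=-(1+o(1))\sqrt{b_0t}$, which $\sigma$ cannot cross. Hence $t_1\leq C\lambda^3$ and $\sigma\leq-c\lambda^{3/2}$.

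By (\ref{hexp}), $h(\sigma(t),t)$ is decreasing and $|dh/d\sigma|\leq C\lambda$. Thus Lemma \ref{tail} applies with $\delta_1=C\lambda$. Since $\rho\geq c\lambda^7$, it gives
\begin{equation}\label{tailA}
|A|\leq C+C\rho^{-1}e^{-cd/\rho}\qquad\text{where }d\geq2\rho .
\end{equation}

On the region $\{|\zeta|\leq r_0,\ s-\sigma\geq2\rho\}$, subtracting the graphical equations shows that $k=|f^\pm\mp\bar f|^2$ satisfies
$$(\partial_t-g^{ij}\partial_i\partial_j)k\leq Ck+C\lambda^{200}.$$
The function $B$ from the proof of Lemma \ref{tail}, with $\ell=s$, is a supersolution for this operator as well. So $e^{-Ct}k$ is at most a constant times
$$B+\lambda^{200}(1+t)+\exp\big((|\zeta|^2-r_0^2)/\lambda+Ct/\lambda^2\big).$$
By (\ref{tail2}), (\ref{tailA}) and interpolation,
\begin{equation}\label{close}
|f^\pm\mp\bar f|+|Df^\pm\mp D\bar f|\leq C\lambda^{50}
\end{equation}
where $|\zeta|\leq r_0/4$ and $s-\sigma\geq2\rho/\sqrt\lambda$. For fixed $K\geq2$, integrate (\ref{tailA}) from this region back to the point $\zeta_K=\zeta(X)+K\rho$. We obtain
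$$\rho^{-1}|f^\pm\mp\bar f|+|Df^\pm\mp D\bar f|\leq Ce^{-cK}+o(1)\qquad\text{at }\zeta_K .$$

So the limits in Lemma \ref{blow} have asymptotic directions $\nu_0^\pm$, and the rescaled surfaces converge to $\LL$. By (L4),
\begin{equation}\label{gap}
\hat f(\zeta_K)=\rho\big((-2\varphi,0)+O(e^{-cK})+o(1)\big).
\end{equation}
Compare this with $2\bar f(\zeta_K)$ and let $K$ be large. The second component gives $x(X)=o(\rho)$, and then the first gives $\varphi\rho=(1+o(1))h(\sigma,t)$.

Thus the tip conditions and the second condition in (\ref{boot1}) hold with room to spare. The flow therefore continues until the time $t_2$ at which $h(\sigma,t_2)=\lambda^7$. Then $\sigma$ is at distance $\asymp\lambda^{11/2}$ from the zero of $h$, at which $-h_s\asymp\lambda^{3/2}$. The remaining claims follow from (\ref{tailA}), (\ref{close}) and the inverse function theorem. \QED

We now follow the double point. Let $\delta>0$ be small. In the rest of this section, $o(1)$ denotes a quantity which tends to zero with $\delta$, provided that $\lambda$ is small in terms of $\delta$. Consider an interval $[t_2,t_1]$ on which $Y(t)$ continues as a zero of $\hat f$ and:
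\begin{itemize}
\item[(a)] $N_t$ has an $\varepsilon$-tip;
\item[(b)] $\kappa>0$, $L>0$, $|x(Y)-x(X)|\leq L$ and $\frac12\leq\varphi\rho/(\kappa L)\leq2$;
\item[(c)] $L\leq\kappa^2$, and $|A|\leq\kappa^2/L$ over $|\zeta-Y|\leq L/2$;
\item[(d)] $m\leq\delta$, so that $\kappa\leq C\delta$.
\end{itemize}

\begin{lemma}\label{second}
On $[t_2,t_1]$, conditions {\rm(a)}, {\rm(b)} and {\rm(c)} hold with room to spare. More precisely, $L$ is decreasing, $\rho^{-1}(N_t-X)$ is $o(1)$-close to $\LL$, and for $t'\leq t$,
\begin{equation}\label{slow}
\Big|\frac1{\kappa(t)}-\frac1{\kappa(t')}\Big|\leq C\sqrt\delta\,\Big(1+\log\frac{L(t')}{L(t)}\Big),
\end{equation}
\begin{equation}\label{law}
\varphi\rho=(1+o(1))\kappa L,\qquad X'=\frac{e_s+o(1)}\rho,\qquad x(Y)-x(X)=o(L).
\end{equation}
Where $d\geq2\rho$ and $|\zeta-Y|\leq3L$, we have on the sheet $f^\pm$
\begin{equation}\label{nu}
\dist(\nu,\nu^\pm(t))\leq C(e^{-cd/\rho}+\kappa^2).
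\end{equation}
\end{lemma}

\pf {\it Step 1: slow variation.} By (c), $|\partial_tf^\pm|+|D^2f^\pm|\leq C\kappa^2/L$ near $Y$. Hence $|Y'|\leq C\kappa/L$, which is much less than $1/\rho$. So $L$ decreases, and $dt\asymp\kappa L\,|dL|$.

Take a time interval on which $L$ changes by a factor at most $11/10$ and $\kappa$ by a factor at most $2$. Its length is $O(\kappa L^2)$. Hence $Y$ moves by $O(\kappa^2L)$, and $f^\pm$ changes by $O(\kappa^3L)$ near $Y$. Interpolating with the bound for $D^2f^\pm$ on a disc of radius $\sqrt\kappa L$, we see that $Df^\pm(Y)$ changes by $O(\kappa^{5/2})$, and hence so does $\kappa$. The restriction on $\kappa$ is therefore superfluous, and (\ref{slow}) follows. The same argument gives
\begin{equation}\label{slow2}
|\log\kappa(t)-\log\kappa(t')|\leq o(1)\big(1+\log(L(t')/L(t))\big).
\end{equation}
In particular $L/\kappa^2\leq C\lambda^{5/2}$, and $\rho(t)\leq10\rho(t')$ for all $t'\leq t$.

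{\it Step 2: curvature.} We split the integral in (\ref{tail1}) into three parts. Write $\tilde L=L(t')$ and $\tilde\kappa=\kappa(t')$.

The times $t'\geq t_2$ with $\tilde L\leq2L$ contribute at most $C\rho^{-2}e^{-cd/\rho}$. For the other times $t'\geq t_2$ we have $\sigma(t)-\sigma(t')\asymp\tilde L$. By (\ref{slow}) they contribute at most
$$C\int_{2L}^{L(t_2)}(\tilde\kappa\tilde L)^{-3}e^{-c/\tilde\kappa}\,d\tilde L\leq CL^{-2}e^{-c/\kappa}.$$
For $t'<t_2$ we apply (\ref{tail2}) at time $t_2$, with $d+\sigma(t)-\sigma(t_2)$ in place of $d$. The result is at most $C+C\rho^{-2}e^{-cd/\rho}$ if $L\geq L(t_2)/2$, and at most $C$ otherwise. Altogether,
\begin{equation}\label{tailB}
|A|\leq C\rho^{-1}e^{-cd/\rho}+o(1)\,\kappa^2/L\qquad\text{where }d\geq2\rho .
\end{equation}
This improves (c). To get (\ref{nu}), join $\zeta$ to $Y$ by a path of length $O(L)$ which first runs a distance $10L$ in the direction $e_s$, and integrate (\ref{tailB}).

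{\it Step 3: the tip.} By (\ref{tailB}), (\ref{nu}) and (d), Lemma \ref{blow} applies to any sequence with $\delta\to0$, and the limit is $\LL$. This improves (a), and gives the formula for $X'$ and also (\ref{gap}). On the other hand, Taylor's formula at $Y$ and (\ref{tailB}) give
\begin{equation}\label{taylor}
\hat f(\zeta_K)=D\hat f(Y)(\zeta_K-Y)+O(\rho e^{-cK}+\kappa^2L).
\end{equation}
Since $D\hat f(Y)={\rm diag}(0,2\tan\varphi)+O(\delta)$, the second component gives $x(Y)-x(X)=o(L)$. Subtract from the first component $(\hat w_x/\hat v_x)(Y)$ times the second. The linear term becomes
$$-\frac{\det D\hat f}{\hat v_x}(Y)\,(L-K\rho)=-(2+o(1))\kappa L .$$
Comparing with (\ref{gap}) we obtain $\varphi\rho=(1+o(1))\kappa L$. This improves (b). \QED

It remains to improve (d). The estimates above allow $\nu^\pm$ to move by a small amount at each scale, and they do not bound the sum of these amounts.

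Let $X_*$ be the double point over $Y(t_1)$, and put $T_*=t_1+\kappa(t_1)L(t_1)^2/(2\varphi)$. Let $\chi$ be a fixed cutoff on $N_t$ which equals $1$ except near $\Gamma$. With $\Phi$ centered at $(X_*,T_*)$, define
$$I_F=\int\chi F(\nu)\Phi,\qquad p=\Phi(X(t),t),$$
$$\EE=\int\chi|A|^2\Phi,\qquad\DD=\int\chi\Big|H+\frac{r\nabla^\perp r}{2\tau}\Big|^2\Phi .$$

\begin{lemma}\label{lyap}
On $[t_2,t_1]$ we have $p\leq C\EE$. For every smooth $F$,
\begin{equation}\label{endpoint}
I_F=F(\nu^+)+F(\nu^-)+O(\kappa^2),\qquad|I_F'|\leq C(\EE+\DD+1).
\end{equation}
For every $F$ in a fixed $C^2$ neighborhood of $F_*$,
\begin{equation}\label{mono}
I_F'\leq-c(\EE+\DD)+C .
\end{equation}
\end{lemma}

\pf By (\ref{law}), $L'=-(1+o(1))\varphi/(\kappa L)$. Integrating with the help of (\ref{slow2}), we get
\begin{equation}\label{align}
\tau=(1+o(1))\frac{\kappa L^2}{2\varphi},\qquad\frac{X_*-X(t)}{2\tau}=\frac{e_s+o(1)}\rho .
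\end{equation}
For the second formula we also used (\ref{nu}) and $|Y(t_1)-Y(t)|\leq C\kappa^2L$. Thus the Gaussian weight grows, near the tip, at exactly the rate of the weight $e^s$ on the translator.

Integrating the bound for $\partial_tf^\pm$ from $t$ to $t_1$ shows that both sheets pass within $C\kappa^3L$ of $X_*$. Over $|\zeta-Y|\leq L/2$ they satisfy (c), and $\sqrt\tau\asymp\sqrt\kappa L$. The surfaces $N_t$ have bounded area ratios, so the rest of $N_t$ has Gaussian area $O(e^{-c/\kappa})$. This proves the first formula in (\ref{endpoint}). By (\ref{gauss}) and (\ref{huisken}),
\begin{equation}\label{deriv}
\begin{split}
I_F'={}&-\int\chi\Hess F(\nabla\nu,\nabla\nu)\Phi-\int\chi F\Big|H+\frac{r\nabla^\perp r}{2\tau}\Big|^2\Phi\\
&+O(1+\varepsilon_g\EE),
\end{split}
\end{equation}
which gives the second.

To prove (\ref{mono}), fix a large $K$ and divide $N_t$ into three parts.

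On the {\it near part} $d\leq K\rho$, use the rescaled coordinate $Z=(\,\cdot-X(t))/\rho$. By (\ref{align}) and the convexity of $r^2$, we have $\Phi\leq p\,e^{s(Z)+o(1)|Z|}$, and $\Phi/p\to e^{s(Z)}$ on compact sets. On this part $s(Z)\leq2K-\frac12|\zeta(Z)|$. Hence
\begin{equation}\label{dom}
\Phi\leq C(K)\,p\,e^{-c|Z|}.
\end{equation}
Since $|A|\leq C/\rho$, the near part contributes an amount $\asymp p$ to $\EE$. By dominated convergence, its contribution to $\int\Hess F_*(\nabla\nu,\nabla\nu)\Phi$ is
$$p\,\Big(\int_{\LL\cap\{d\leq K\}}\Hess F_*(\nabla\nu,\nabla\nu)e^s+o(1)\Big).$$
By Lemma \ref{flux}, this is at least $\sqrt{2\pi\mu}\,p$ when $K$ is large.

On the {\it middle part}, where $d\geq K\rho$ and $|\zeta-Y|\leq3L$, the plane $\nu$ is close to $\nu_0^\pm$ by (\ref{nu}) and (d). So $\Hess F_*\geq1$ there.

The remaining {\it far part} contributes at most $C\rho^{-2}e^{-L^2/\tau}$ to $\EE$. This is $o(p)$, because $p=(4\pi\tau)^{-1}e^{-(1+o(1))L^2/4\tau}$ and $L^2/\tau\asymp\tau/\rho^2\asymp1/\kappa$.

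Adding the three parts gives $\int\chi\Hess F_*(\nabla\nu,\nabla\nu)\Phi\geq c\,\EE-C$. This inequality persists for $F$ close to $F_*$ in $C^2$. Since $F_*\geq1$, (\ref{mono}) follows from (\ref{deriv}). \QED

We can now improve (d). Apply (\ref{mono}) to $F_*$ between $t_2$ and $t_1$, and use (\ref{endpoint}), (\ref{Fsum}) and Lemma \ref{first}. We obtain
$$\kappa(t_1)+m(t_1)^2\leq C\big(\kappa(t_2)+m(t_2)^2+t_1-t_2\big)\leq C\lambda^{3/2}.$$
Fix $\delta$ small, and then take $\lambda$ so small that the right side is less than $\delta^2/4$. All of (a)--(d) then hold with room to spare.

As long as $L$ is bounded below, so are $\kappa$ and $\rho$, by (\ref{slow}). The curvature is then bounded and the flow continues. Since $dt\asymp\kappa L\,|dL|$, the distance $L$ tends to zero at a finite time $T$. At that time $\rho\to0$, and both $X(t)$ and the double point tend to a point $Y_\infty$. The interior estimate gives property (i).

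\section{The blow-up rate}

In this section we finish the proof of Theorem \ref{local}. The flow is now fixed, and $o(1)$ refers to $t\to T$. Letting $t_1\to T$, we may use Lemma \ref{lyap} and its proof with center $(Y_\infty,T)$. Put
$$\tau=T-t,\qquad S=\log\frac1\tau,\qquad a=\frac{\dist^2(X(t),Y_\infty)}{4\tau},\qquad W(t)=\int_t^T(\EE+\DD).$$
Then $a\asymp1/\kappa$, $4\pi\tau p=e^{-a}$ and $\tau\leq C\kappa^2$. By (\ref{mono}), $W$ is finite. Since $p\leq C\EE$,
\begin{equation}\label{summable}
\int^\infty e^{-a}\,dS<\infty .
\end{equation}

\begin{lemma}\label{limits}
Properties {\rm(ii)} and {\rm(iii)} hold. Moreover $\kappa\to0$, the product $a\kappa$ has a positive limit, and $a=(1+o(1))\,\tau V^2$.
\end{lemma}

\pf By (\ref{summable}) and (\ref{slow}), $\kappa\to0$. Apply (\ref{endpoint}) to functions $F$ which are local coordinates near one of $\nu_0^\pm$ and vanish near the other. We find that $\nu^\pm(t)$ converge to planes $\nu_\infty^\pm$, and that
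\begin{equation}\label{drift}
m_\infty:=\dist(\nu^+,\nu_\infty^+)+\dist(\nu^-,\nu_\infty^-)\leq C(W+\kappa^2).
\end{equation}
The limit planes are distinct and not transverse, so they meet along a line. At scale $\sqrt\tau$ the two sheets have curvature $O(\kappa^{5/2})$ and pass within $O(\kappa^{5/2})$ of $Y_\infty$. This gives (iii).

By Lemma \ref{blow}, (\ref{tailB}) and (\ref{nu}), the surfaces $\rho^{-1}(N_t-X)$ converge to a single Joyce-Lee-Tsui translator, with asymptotic directions $\nu_\infty^\pm$. The convergence is smooth by parabolic regularity. If ${\bf v}$ is the velocity of this translator, then $\rho X'\to{\bf v}$.

For large fixed $R$, a point at distance at least $R\rho$ from $X$ has a backward parabolic neighborhood of size $c\sqrt R\,\rho$ which misses the tip discs. By the interior estimate, $\rho|A|\leq C/\sqrt R$ there. Together with (L1), this gives $V=(1+o(1))|{\bf v}|/\rho$, and (ii) follows.

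Repeating the computation after (\ref{taylor}) with the limiting translator in place of $\LL$, we see that $\rho/(\kappa L)$ converges. Let ${\bf v}_s$ be the $s$-component of ${\bf v}$. Then $L'=-({\bf v}_s+o(1))/\rho$. Now that $\kappa\to0$, the factor $o(1)$ in (\ref{slow2}) tends to zero at late times. Integration gives
$$\tau=(1+o(1))\frac{\rho L}{2{\bf v}_s},\qquad\dist(X,Y_\infty)=(1+o(1))\frac{|{\bf v}|L}{{\bf v}_s}.$$
The remaining claims follow. \QED

By Lemma \ref{limits}, property (iv) is a consequence of the next lemma.

\begin{lemma}
We have $a=(1+o(1))\log S$.
\end{lemma}

\pf {\it Lower bound.} Regard $\kappa$ as a function of a pair of planes. The functions $2\kappa$ and $F_*(\nu^+)+F_*(\nu^-)$ have the same differential at $(\nu_0^+,\nu_0^-)$. Changing $F_*$ by $O(\delta)$ in $C^2$, we get a function $F$ for which this holds at $(\nu_\infty^+,\nu_\infty^-)$ instead. It still satisfies (\ref{mono}). Hence
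$$cW-C\tau\leq I_F(t)-I_F(T)=2\kappa+O(m_\infty^2+\kappa^2).$$
Combining this with (\ref{drift}) gives $m_\infty+W\leq C\kappa$, and so $I_F(t)-I_F(T)=(2+o(1))\kappa$.

Since $I_F-Ct$ is decreasing, we have $\kappa(t')\leq(1+o(1))\kappa(t)$ for $t'\geq t$. That is, $a$ is increasing up to a factor $1+o(1)$. The part of (\ref{summable}) over $[S/2,S]$ is then at least $\frac12Se^{-(1+o(1))a}$. Hence $a\geq(1-o(1))\log S$.

{\it Upper bound.} Fix a small $\eta>0$. By (\ref{slow}) and Lemma \ref{limits}, for large $S'\leq S$,
\begin{equation}\label{aslow}
a(S')\geq(1-\eta/4)\,a(S)-\tfrac14(1+S-S').
\end{equation}
In particular $a\leq S/2$ and $p\geq1$ at late times.

Let $\chi_2$ be a cutoff which vanishes on the tip disc and equals $1$ for $|\zeta-\zeta(X)|\geq2\rho$. Apply (\ref{huisken}) to $\chi\chi_2Q$ and use Lemma \ref{sub}. The terms containing derivatives of $\chi_2$ are $O(\rho^{-4})$, on a set of area $O(\rho^2)$ where $\Phi\leq Cp$. The other error terms contribute $O(\rho^{-2})$. Hence
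$$\frac d{dt}\int\chi\chi_2Q\,\Phi\leq C\rho^{-2}p .$$
Now $\rho^{-2}p\,dt\asymp ae^{S-a}\,dS$. Integrating and using (\ref{aslow}), we get
\begin{equation}\label{energy}
\tau\EE\leq C(\eta)\,e^{-(1-\eta)a}.
\end{equation}

Let $\hat F$ be a smooth function equal to $F-F(\nu_\infty^\pm)$ near $\nu_\infty^\pm$. Then $I_{\hat F}=2\kappa+O(\kappa^2)$. Let $\eta_1>0$. By (\ref{nu}), we have $|\hat F(\nu)|\leq\eta_1$ on the middle part, if $K$ is large in terms of $\eta_1$ and $t$ is close to $T$. By (\ref{dom}) and the estimate for the far part, the other two parts contribute at most $C(\eta_1)p$ to $\DD$. So (\ref{deriv}) gives
$$|I_{\hat F}'|\leq C(\eta_1)(\EE+1)+\eta_1\DD .$$
Since $W\leq C\kappa$, it follows that for $t<t'$ close to $T$,
\begin{equation}\label{loc}
\kappa(t)-\kappa(t')\leq C(\eta_1)\int_t^{t'}\EE+(C\eta_1+o(1))\,\kappa(t).
\end{equation}

Given $t'$, let $t$ be the last earlier time at which $\kappa(t)=(1+\eta)\kappa(t')$. On $[t,t']$ we have $a\geq(1-2\eta)a(t')$. Take $\eta_1$ much smaller than $\eta$. Then (\ref{loc}) and (\ref{energy}) give
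$$\frac{c\,\eta}{a(t')}\leq C(\eta)\,S(t')\,e^{-(1-3\eta)a(t')}.$$
As $\eta$ is arbitrary, $a\leq(1+o(1))\log S$. \QED

This completes the proof of Theorem \ref{local}.

\section{Symplectic and Lagrangian examples}

In this section we prove Theorem \ref{main}. By Theorem \ref{local} and the openness of admissibility, it is enough to find admissible surfaces of each kind, with $C_1$ independent of $\lambda$. We may multiply the metric of $M$ by a large constant, since this only rescales the flow.

Put $u=-w+iv$. Then $\zeta$ and $u$ are complex coordinates for which ${\rm Re}\,\Omega$ is the standard K\"ahler form. The surface constructed in Section 4 was defined over $|\zeta|\leq6r_0$. Over $5r_0\leq|\zeta|\leq6r_0$ we interpolate linearly between its two-valued function $u$ and $c_2\sqrt\zeta$, where $c_2=\mu\sqrt{r_0}$. We then continue by the parabola $\zeta=u^2/c_2^2$. By the sign property, the result is an embedded plane $\Pi_\lambda$. All slopes outside the tip disc are $O(\sqrt\mu)$, and ${\rm Re}\,\Omega=\cos\theta$ on the tip disc. So $\Pi_\lambda$ is symplectic, with $\cos\alpha\geq1-C\mu$.

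\medskip\noindent{\it Proof of (2).} Scale up the Fubini-Study metric, and take $(\zeta,u)$ to be the correspondingly scaled affine coordinates. The closure of $\Pi_\lambda$ is an embedded sphere of degree two, which agrees with a smooth conic outside a fixed ball. The conic has an isometry exchanging its two branch points over the $\zeta$-line. Its curvature is largest near these points, and is bounded independently of the scale. For a large scale the sphere is therefore admissible, and $\cos\alpha\geq1-C\mu$. \QED

\noindent{\it Proof of (1).} For large $|u|$, replace the parabola by $\zeta=R(|u|)e^{2i\arg u}$. Here $R$ returns to zero so slowly that $2RR'>-|u|$, which keeps the graph symplectic. The new surface $\Pi_\lambda'$ agrees with the $u$-plane outside a fixed compact set.

We check that $\Pi_\lambda'$ is isotopic to the $u$-plane through embedded symplectic surfaces, with compact support. Parametrize it as $(\zeta(z),u(z))$, where $z=y+i\xi$ near the tip. We can arrange that $\zeta$ is even, that $u$ is odd, and that $u=z$ for $|z|\geq R_1$. We can also arrange that the surface is still the parabola for $R_1\leq|z|\leq2R_1$, that $|u|<2R_1$ for $|z|<2R_1$, and, by the sign property, that the segment from $u(z)$ to $z$ avoids $0$ for $z\neq0$. A surface so parametrized is symplectic when ${\rm Jac}\,\zeta+{\rm Jac}\,u>0$, and ${\rm Jac}\,\zeta>0$ for $0<|z|\leq2R_1$. We deform it in three steps.
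\begin{itemize}
\item Multiply $u$ by a nondecreasing function of $|z|$, deformed from $1$ to a function which is a small constant for $|z|\leq R_1$ and equals $1$ for $|z|\geq2R_1$.
\item On $|z|\leq R_1$, deform $u$ linearly to the same small multiple of $z$. The surface stays symplectic near $z=0$ because $Du(0)$ is diagonal and positive, and elsewhere because the constant is small.
\item Now that $u$ is an orientation preserving diffeomorphism, scale $\zeta$ to zero.
\end{itemize}
The surfaces stay embedded in the first two steps because $u(z)\neq u(-z)$ for $z\neq0$.

Let $\Sigma\subset M$ be an embedded symplectic surface. After a local Hamiltonian isotopy it has a complex tangent plane at some point. Choose Darboux coordinates, unitary at that point, in which $\omega={\rm Re}\,\Omega$ and $\Sigma=\{\zeta=0\}$. Scale up the metric and the coordinates, and replace a large disc of $\Sigma$ by the corresponding part of $\Pi_\lambda'$. When the scale is large in terms of $\lambda$, the result is admissible. It is embedded and symplectically isotopic to $\Sigma$, and so are all nearby surfaces. \QED

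\noindent{\it Proof of (3).} Let $M$ be the product of a large square torus in the variable $\zeta$ and one in the variables $(w,v)$. Choose two distant points of the first torus. Place $\Delta_\lambda$ over one of them and a fixed disc $\Delta_{\lambda_1}$ over the other. Cut their potentials off to zero at distances between $5r_0$ and $6r_0$, and continue by the zero potential on a double cover of the torus branched at the two points. This gives an admissible immersed Lagrangian surface of genus two, with Lagrangian angle $O(\sqrt\mu)$. \QED

\begin{remark}
Theorem \ref{local} uses no K\"ahler structure, and its hypotheses are open in the metric too. Hence every closed Riemannian four-manifold contains an open set of embedded surfaces with translating singularities, and these singularities persist under perturbation of the metric.
\end{remark}

\begin{remark}
The flows in {\rm(1)} and {\rm(2)} are symplectic for all $t<T$, by \cite{CL1} and \cite{W1}. They start embedded but acquire double points, in agreement with the result of \cite{Sz} on nondegenerate Lagrangian teardrops. The two planes of the tangent flow meet along a line, so they are not complex for any one complex structure.
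\end{remark}

\end{document}
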